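# Sharp spectral cluster bounds for Lipschitz and Hölder metrics in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured $L^q$ bounds for spectral clusters of Lipschitz metrics, in every dimension, for every $q$, and with no logarithmic loss. The bounds hold for orthonormal systems with the optimal Schatten exponent. For $C^s$ metrics with $0<s<2$ we obtain the sharp power of the frequency for every $q$, in weak-type form at one critical exponent.

## 1. Introduction

Let $M$ be a compact smooth manifold without boundary, of dimension $n\ge2$, and put $d=n-1$. Let $P$ be the self-adjoint operator on $L^2(m\,dx)$, defined by its quadratic form, which locally reads $P=-m^{-1}\partial_iG^{ij}\partial_j$. Here $G>0$ and $m>0$ are of class $C^s$ with $0<s\le2$. By $C^1$ we mean Lipschitz, and by $C^2$ we mean $C^{1,1}$. This includes the Laplace–Beltrami operator of a $C^s$ metric.

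Put $\sigma=\min(s,1)$, and let $E_\lambda$ be the spectral subspace of $\sqrt P$ for $[\lambda,\lambda+\lambda^{1-\sigma}]$, where $\lambda\ge1$. We study the inequality
$$\Big\|\sum_j\nu_j|f_j|^2\Big\|_{L^p(M)}\le C\lambda^{\kappa}\|\nu\|_{\ell^\alpha},\qquad (f_j)\subset E_\lambda\ \text{orthonormal}.\tag{1.1}$$
For one function it says $\|f\|_{L^q}\lesssim\lambda^{\kappa/2}\|f\|_{L^2}$, with $q=2p$. Define
$$b=\min\Big(s,\frac2s-1\Big),\qquad p_s=\frac{n+1+b}{n-1},\qquad \kappa_s(p)=\max\Big\{\Big(\frac{2d}{2+s}+1-\sigma\Big)\frac1{p'},\ \frac n{p'}-\sigma\Big\}.$$
The two expressions in the maximum agree at $p=p_s$. In particular $p_2=\frac{n+1}{n-1}$ and $p_1=\frac{n+2}{n-1}$. Known examples [SS1, ST, KST1] show that $\kappa\ge\kappa_s(p)$ is necessary in the class of $C^s$ coefficients.

### Previous results

* For one function, Sogge [So] proved (1.1) with $\kappa=\kappa_2(p)$ for smooth metrics. Smith [Sm1] extended this to $s=2$.
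* For $s<2$, Smith [Sm2] and Koch–Smith–Tataru [KST1] obtained $\kappa_s(p)$ for $p\le p_2$ and for $p=\infty$.
* To my knowledge, the best result in between is that of Koch–Smith–Tataru [KST2], for $s=1$. For $n=2$ they obtain $\kappa_1(p)$ up to a logarithmic loss when $6<q\le8$. For $n\ge3$ they obtain it for $q>\frac{6n-2}{n-1}$, and leave $\frac{2(n+1)}{n-1}<q\le\frac{6n-2}{n-1}$ open.
* For orthonormal systems and smooth metrics, Frank and Sabin [FS] proved (1.1) with $\alpha=\frac{2p}{p+1}$ for $p\le p_2$ and $\alpha=\frac{pd}n$ for $p\ge p_2$.
* Cuenin, Nguyen and Su [CNS] obtained the same $\alpha$ for $C^s$ metrics. Their power of $\lambda$ is $\kappa_s(p)$ for $p\le p_2$, but it is larger when $s<2$ and $p_2<p<\infty$. They ask whether their $\alpha$ can be improved.

### New results

**Theorem 1.** *Let $s=1$ and $n\ge2$. Then (1.1) holds for all $1\le p\le\infty$, with*
$$(\kappa,\alpha)=\Big(\frac{2(n-1)}{3p'},\ \frac{3p}{p+2}\Big)\ \text{ if }p\le\frac{n+2}{n-1},\qquad (\kappa,\alpha)=\Big(\frac n{p'}-1,\ \frac{p(n-1)}n\Big)\ \text{ if }p\ge\frac{n+2}{n-1}.$$
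*The power $\kappa=\kappa_1(p)$ is optimal among Lipschitz metrics. For this $\kappa$, the exponent $\alpha$ is optimal for every $M$ and every $P$.*

This proves the conjectured bounds stated in [KST2] in full, and it settles the question of [CNS] for Lipschitz metrics. For example, let $n=2$. At $q=6$ the Schatten exponent $3/2$ of [CNS] becomes $9/5$. At $q=8$ their power $\lambda^{7/12}$ becomes $\lambda^{1/2}$.

**Theorem 2.** *Let $0<s<2$, $s\neq1$ and $n\ge2$. Then (1.1) holds with the optimal power $\kappa=\kappa_s(p)$ for every $p\ne p_s$. One can take*

* *$\alpha=\frac{2p}{p+1}$ for $p<p_s$;*
* *$\alpha=\frac{pd}{n}$ for $p\ge p_1$, and this is optimal in the class of $C^s$ coefficients;*
* *$1/\alpha$ affine in $1/p$ in between.*

*At $p=p_s$ the estimate holds from $\ell^{\alpha,1}$ to $L^{p,\infty}$, with $\alpha=\frac{2p}{p+1}$.*

Interpolating between $p_2$ and $p_1$ also gives the Schatten exponent of [CNS] with a strictly smaller power of $\lambda$, for all $0<s<2$ and $p_2<p<\infty$.

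Two points are not settled when $s\ne1$: the strong-type bound at $p_s$, and the optimal $\alpha$ for $p<p_1$.

**Corollary.** *The bounds of Theorem 1 hold for the Dirichlet and Neumann Laplacians on a smooth compact Riemannian manifold with boundary.*

Indeed, the doubled manifold has a Lipschitz metric, and eigenfunctions extend to it by reflection. For $n\ge5$ this enlarges the range $q\ge4$, in which Smith and Sogge [SS2] proved the smooth-case bound, to $q\ge\frac{2(n+2)}{n-1}$. An orthonormal result for surfaces with boundary, due to Cuenin and Su, is announced in [CNS].

### Methods and credit

For Theorem 2 we smooth the coefficients at a scale that depends on the height of the level set being estimated. Smoothing combined with short time intervals comes from the work of Tataru and Smith. The level-set $TT^*$ argument goes back to Tomas and Bourgain, and its Schatten form is in the spirit of [FS].

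For Theorem 1 we use a Morawetz estimate whose convex weight is the Brenier potential of the dual function. Testing a conservation law against a Brenier potential is the idea behind Serre's compensated integrability [Se]. The tube scale is that of [KST2]. The convex sets of Section 6 are a version of Macbeath regions, as in [ELR].

Besides textbook tools and Brenier's theorem [Br], the upper bounds use one earlier result, the case $p=\infty$ [Sm2, KST1]:
$$\|f\|_{L^\infty}\lesssim\lambda^{(n-\sigma)/2}\|f\|_{L^2},\qquad f\in E_\lambda.\tag{1.2}$$

## 2. Reduction to two estimates on $\mathbb R^n$

Unlabelled norms are Hilbert space norms or operator norms, and $D=-i\nabla$. Throughout, $\mathcal H$ is a finite-dimensional Hilbert space and $(f_j)$ is an orthonormal system in it. We use three elementary facts.

First, if $A$ maps $\mathcal H$ linearly to functions, then
$$\Big\|\sum\nu_j|Af_j|^2\Big\|_{p}\le\|A\|_{\mathcal H\to L^2}^{2/p}\|A\|_{\mathcal H\to L^\infty}^{2/p'}\|\nu\|_{\ell^p}.\tag{2.1}$$
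The case $p=1$ is trivial, the case $p=\infty$ is Bessel's inequality, and the rest follows by interpolation.

Second, for $\beta\in C_c^\infty$, Schur's test gives
$$\|[c,\beta(D/\lambda)]\|\lesssim\lambda^{-1}\|\nabla c\|_\infty.\tag{2.2}$$

Third, the map $\nu\mapsto\sum\nu_j|Af_j|^2$ is linear. For $p>1$, a weak-type bound on indicator sequences is equivalent to a bound $\ell^{\alpha,1}\to L^{p,\infty}$. Real interpolation with a second bound, having different $\alpha$ and different $p$, gives strong bounds at the intermediate exponents whenever $\alpha\le p$ there.

Now let $g$ be a real symmetric matrix function on $\mathbb R^n$ with $C^{-1}I\le g\le CI$ and $|\nabla g|\le C$. Put $L=g^{ij}\partial_i\partial_j+\lambda^2$. A *quasimode map* at frequency $\lambda$ is a linear map $U:\mathcal H\to L^2(\mathbb R^n)$ such that
$$\operatorname{supp}\widehat{Uf}\subset\{C^{-1}\lambda\le|\zeta|\le C\lambda\},\qquad\|Uf\|+\lambda^{-1}\|LUf\|\le C\|f\|.$$

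**Proposition A.** *Let $0<s\le2$. Assume in addition that*
$$|g(z)-g(z')|\lesssim\lambda^{s-1}|z-z'|^s\ \text{ if }s\le1,\qquad|\nabla g(z)-\nabla g(z')|\lesssim|z-z'|^{s-1}\ \text{ if }s>1.\tag{2.3}$$
*Then for $p=p_s$ and every quasimode map $U$,*
$$\Big\|\sum_{j=1}^N|Uf_j|^2\Big\|_{L^{p,\infty}}\lesssim\lambda^{n/p'-1}N^{\frac{p+1}{2p}}.$$

**Proposition B.** *For $p=\frac{n+2}{n-1}$, $\alpha=\frac{n+2}n$ and every quasimode map $U$,*
$$\Big\|\sum\nu_j|Uf_j|^2\Big\|_{L^p}\lesssim\lambda^{n/p'-1}\|\nu\|_{\ell^\alpha}.$$

For bounded $\lambda$ both propositions follow from (2.1) and Bernstein's inequality, so in proving them we take $\lambda$ large.

**Deduction of the upper bounds in Theorems 1 and 2.** Put $\Lambda=\lambda^\sigma$. Let $f\in E_\lambda$ with $\|f\|=1$, and let $u$ be $f$ times a smooth cutoff in a chart. Extend $G,m$ to $\mathbb R^n$. Write
$$\|u\|_{\pm}=\|\langle D/\lambda\rangle^{\pm1}u\|,\qquad \mathcal L=\lambda^{-2}\partial_iG^{ij}\partial_j+m.$$
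Since $\|\nabla f\|\lesssim\lambda$ and $\|(P-\lambda^2)f\|\lesssim\lambda^2/\Lambda$, we have
$$\|u\|_+\lesssim1,\qquad\|\mathcal Lu\|_-\lesssim\Lambda^{-1}.\tag{2.4}$$
If $s<1$, mollify $G$ and $m$ at scale $\lambda^{-1}$. This changes them by $O(\Lambda^{-1})$, so (2.4) persists. In all cases their Lipschitz constants are now $O(\lambda/\Lambda)$.

Split $u=u^{\rm lo}+u^{\rm mid}+u^{\rm hi}$ smoothly into frequencies $\ll\lambda$, $\approx\lambda$ and $\gg\lambda$. By (2.2), each piece satisfies (2.4). For $v=u^{\rm lo}$ or $u^{\rm hi}$ we have $|\langle\mathcal Lv,v\rangle|\gtrsim\|v\|_+^2$, so $\|v\|\lesssim\Lambda^{-1}$. Also $\|v\|_\infty^2\lesssim\lambda^n/\Lambda$ by (1.2). By (2.1), these two pieces contribute $O(\lambda^{n/p'-\sigma}\|\nu\|_{\ell^p})$ to (1.1).

Let $\mathcal L'=\lambda^{-2}G^{ij}\partial_i\partial_j+m$. Then $\|(\mathcal L-\mathcal L')u^{\rm mid}\|\lesssim\Lambda^{-1}$. Choose $\beta\in C_c^\infty$ with $\beta(D/\lambda)u^{\rm mid}=u^{\rm mid}$. Commuting $\mathcal L'$ with $\beta(D/\lambda)$ and using (2.2) and (2.4) gives $\|\mathcal L'u^{\rm mid}\|\lesssim\Lambda^{-1}$.

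Put $\ell=\Lambda/\lambda$. Then $Uf=\ell^{n/2}u^{\rm mid}(\ell\,\cdot)$ is a quasimode map at frequency $\Lambda$ for $g=(G/m)(\ell\,\cdot)$, and (2.3) holds with $\Lambda$ in place of $\lambda$. Undoing the scaling turns the constant in Propositions A and B into
$$\ell^{-n/p'}\Lambda^{n/p'-1}=\lambda^{n/p'-\sigma}.$$

Summing over charts, we get the weak-type bound at $p_s$ and the strong bound at $p_1$, both with $\kappa=\kappa_s$. The cases $p=1$ and $p=\infty$ follow from (2.1) and (1.2). Interpolation between $p=1,p_1,\infty$ gives Theorem 1. Interpolation between $p=1,p_s,p_1,\infty$ gives Theorem 2. ∎

## 3. Proof of Proposition A

### A first-order equation

Write $z=(t,x)\in\mathbb R\times\mathbb R^d$ and $\zeta=(\zeta_1,\xi)$. By (2.2), a finite partition of unity and a rotation, we may assume that $u=Uf$ has Fourier support in $\{|\xi|\le c\lambda,\ \zeta_1\approx\lambda\}$, with $c$ small.

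For $|\xi|\le6c$, the equation $g(z)\zeta\cdot\zeta=1$ has one positive and one negative root $\zeta_1$. The positive root parametrizes part of an ellipsoid, so it is uniformly concave in $\xi$. Let $a(z,\xi)$ be this root times a cutoff that equals $1$ for $|\xi|\le5c$. Then $a$ is a smooth function of $(g(z),\xi)$. So $a$ and its $\xi$-derivatives are bounded, Lipschitz, and satisfy (2.3).

Let $A(t)=\lambda a^w(t,x,D_x/\lambda)$ be the Weyl quantization, which is bounded and self-adjoint. We claim that
$$\|(D_t-A)u\|\lesssim\|f\|.\tag{3.1}$$
On the rescaled Fourier support of $u$ we have $\zeta_1-a=e(z,\zeta)(1-g\zeta\cdot\zeta)$, with $e(z,\cdot)$ bounded in $C_c^\infty$. By Schur's test, $e(z,D/\lambda)$ is bounded and its commutator with $g$ is $O(\lambda^{-1})$. Applying it to $\lambda^{-1}Lu$ gives (3.1) for the left quantization of $\lambda a$. The left and Weyl quantizations differ by $O(1)$, again by Schur's test. This proves the claim.

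Differentiating $\|u(t)\|^2$ and using (3.1) gives
$$\sup_t\|u(t)\|\lesssim\|f\|.\tag{3.2}$$

Let $\rho=\sum_{j\le N}|Uf_j|^2$. We shall prove that for all $\theta>0$ and all sets $E$ of finite measure,
$$\int_E\rho\lesssim\frac{N}{\lambda\theta^{2+b}}+N^{1/2}(\lambda\theta)^d|E|.\tag{3.3}$$
This suffices. Take $E=\{\rho>y\}$, and choose $\theta$ so that $N^{1/2}(\lambda\theta)^d$ is a small multiple of $y$. Since $p-1=(2+b)/d$, we get $y^p|E|\lesssim\lambda^{1+b}N^{(p+1)/2}$. Finally $(1+b)/p=n/p'-1$.

If $\lambda\theta^{2+b}\le1$, then (3.3) follows from $\int\rho\lesssim N$. If $\theta\gtrsim1$, it follows from $\rho\lesssim\lambda^d$, which is a consequence of (3.2), Bernstein's inequality and (2.1). So assume that $\theta$ is small and $\lambda\theta^2R\ge1$, where $R=\theta^b$.

### A coarse dispersive estimate

Let $a_\theta$ be $a$ mollified in $x$ at scale $(\lambda\theta)^{-1}$, with an even nonnegative kernel. The following bounds hold, also after any number of $\xi$-derivatives:
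$$\begin{gathered}|a-a_\theta|\lesssim\frac1{\lambda R},\qquad|\nabla_xa_\theta|\lesssim1,\qquad|\partial_x^\beta a_\theta|\lesssim\frac\theta R(\lambda\theta)^{|\beta|-1}\quad(|\beta|\ge2),\\ |\nabla_xa_\theta(t,x,\xi)-\nabla_xa_\theta(t,x',\xi)|\lesssim\frac\theta R+\frac{|x-x'|}{R^2}.\end{gathered}\tag{3.4}$$
For $s\le1$ these are the usual mollifier bounds, since $\lambda^{s-1}(\lambda\theta)^{1-s}=\theta/R$. For $s>1$, use in addition $(\theta R)^{s-1}=\theta/R$ and $(\lambda\theta)^{-1}\le\theta R$.

Let $A_\theta=\lambda a_\theta^w(t,x,D_x/\lambda)$, so that $\|A-A_\theta\|\lesssim R^{-1}$. Let $S(t,r)$ be the unitary propagator of $D_t-A_\theta$. Let $\chi=\chi(D_x/\lambda)$ be a real cutoff to $|\xi|\le2c\lambda$ with $\chi u=u$.

**Lemma 3.** *There is $\epsilon_0>0$ such that*
$$\|S(t,r)\chi\|_{L^1\to L^\infty}\lesssim(\lambda\theta)^d\qquad\text{for }(\lambda\theta^2)^{-1}\le t-r\le\epsilon_0R.$$

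*Proof.* Take the time interval to be $[0,\tau]$. A partition of unity in frequency gives
$$\chi\delta_y(x)=(\lambda\theta)^d\sum_{\eta\in\theta\mathbb Z^d,\ |\eta|\le3c}e^{i\lambda\eta\cdot(x-y)}\varphi_\eta(\lambda\theta(x-y)),$$
with $\varphi_\eta$ bounded in the Schwartz class. Let $(x_\eta,\xi_\eta)$ solve $\dot x=-\nabla_\xi a_\theta$, $\dot\xi=\nabla_xa_\theta$, starting at $(y,\eta)$. For small $\epsilon_0$ we have $|\xi_\eta|\le4c$.

*The trajectories separate.* For $\eta\neq\eta'$, write $\Delta x,\Delta\xi,\Delta\eta$ for the differences, and let $Q=\sup_{[0,\tau]}|\Delta\xi|$. From $|\Delta\dot x|\lesssim|\Delta x|+|\Delta\xi|$ we get $|\Delta x|\lesssim\tau Q$. By (3.4),
$$|\Delta\xi-\Delta\eta|\lesssim\tau\big(\theta/R+\tau Q/R^2+Q\big)\lesssim\epsilon_0(\theta+Q).$$
Since $|\Delta\eta|\ge\theta$, both $\Delta\xi-\Delta\eta$ and $\Delta x$ are $O(\epsilon_0|\Delta\eta|)$. Uniform concavity then gives $\Delta\dot x\cdot\Delta\eta\gtrsim|\Delta\eta|^2$. Hence
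$$|x_\eta(\tau)-x_{\eta'}(\tau)|\gtrsim\theta\tau.\tag{3.5}$$

*Each piece follows its trajectory.* Write the evolution of the $\eta$-th summand as
$$e^{i\lambda(\xi_\eta(t)\cdot(x-x_\eta(t))+\vartheta(t))}\,V\big(t/\tau,\lambda\theta(x-x_\eta(t))\big),\qquad\dot\vartheta=a_\theta(t,x_\eta,\xi_\eta)+\xi_\eta\cdot\dot x_\eta,\quad\vartheta(0)=0.$$
Then $V(0)=\varphi_\eta$ and $D_{t'}V=H^w(X,D_X)V$ for $t'=t/\tau\in[0,1]$. The real symbol $H(X,\Xi)$ is
$$\lambda\tau\,a_\theta\big(t,\ x_\eta+X/(\lambda\theta),\ \xi_\eta+\theta\Xi\big)$$
minus its first-order Taylor polynomial at $X=\Xi=0$.

Put $h=(\lambda\theta^2\tau)^{-1}\le1$ and $Z=(hX,\Xi)$. Since $X/(\lambda\theta)=\theta\tau hX$, (3.4) gives
$$|\nabla_XH|\lesssim\frac\tau\theta\Big(\frac\theta R+\frac{\theta\tau h|X|}{R^2}+\theta|\Xi|\Big)\lesssim\langle Z\rangle,\qquad h|\nabla_\Xi H|\lesssim\tau h|X|+|\Xi|\lesssim\langle Z\rangle.$$
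It also shows that all derivatives of order at least one of $\nabla_XH$ and $h\nabla_\Xi H$ are bounded.

Any symbol $r$ with these two properties can be written as $r=r_0+\sum r_iZ_i$, where $r_0=r\langle Z\rangle^{-2}$ and $r_i=rZ_i\langle Z\rangle^{-2}$ are bounded with all derivatives. By the Calderón–Vaillancourt theorem,
$$\|r^wV\|\lesssim\|V\|+\sum_i\|Z_i^wV\|.$$
Commuting a Weyl operator with $Z_i^w$ applies a component of $\nabla_X$ or $h\nabla_\Xi$ to its symbol. So every iterated commutator of $H^w$ with the $Z_i^w$ has the form $r^w$.

Let $\|V\|_{(l)}$ be the sum of the norms $\|Z^w_{i_1}\cdots Z^w_{i_j}V\|$ over $0\le j\le l$. These are finite because $A_\theta$ is bounded on all weighted Sobolev spaces. The commutator of $H^w$ with such a product maps $V$ to a function of norm $O(\|V\|_{(l)})$. The energy inequality and Gronwall's lemma therefore give $\|V(1)\|_{(l)}\lesssim_l1$.

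By Sobolev embedding, $|V(1,X)|\lesssim\langle hX\rangle^{-d-1}$. Using (3.5),
$$|S(\tau,0)\chi\delta_y(x)|\lesssim(\lambda\theta)^d\sum_\eta\Big\langle\frac{x-x_\eta(\tau)}{\theta\tau}\Big\rangle^{-d-1}\lesssim(\lambda\theta)^d.\qquad∎$$

### Proof of (3.3)

Partition $\mathbb R$ into intervals $J=[t_J,t_J+\epsilon_0R)$. Put $F=(D_t-A_\theta)u$ and $W_Jf=(u(t_J),R^{1/2}F|_J)$. The energy inequality gives
$$\|u(t_J)\|^2\lesssim R^{-1}\|u|_J\|^2+R\|F|_J\|^2.$$
Together with (3.1), (3.2) and $\|A-A_\theta\|\lesssim R^{-1}$, this yields
$$\|W_J\|\lesssim1,\qquad\sum_J\|W_Jf\|^2\lesssim R^{-1}\|f\|^2.$$
So $\gamma_J=\sum_j|W_Jf_j\rangle\langle W_Jf_j|$ satisfies $\|\gamma_J\|_{HS}\lesssim N^{1/2}$ and $\sum_J\operatorname{tr}\gamma_J\lesssim N/R$.

Let $E_J=E\cap(J\times\mathbb R^d)$. By Duhamel's formula $1_{E_J}u=\mathcal TW_Jf$, where
$$\mathcal T(u_0,F_0)(t)=1_{E_J}\chi\Big(S(t,t_J)u_0+iR^{-1/2}\int_{t_J}^tS(t,r)F_0(r)\,dr\Big).$$
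The operator $\mathcal T\mathcal T^*$ has the operator-valued kernel
$$\Big(1+\frac{\min(t,t')-t_J}R\Big)1_{E_J}\chi S(t,t')\chi1_{E_J}.$$
The part with $|t-t'|\le(\lambda\theta^2)^{-1}$ has operator norm $O((\lambda\theta^2)^{-1})$. By Lemma 3, the rest has Hilbert–Schmidt norm $O((\lambda\theta)^d|E_J|)$.

By polar decomposition, $\mathcal T^*\mathcal T=Y^*\mathcal T\mathcal T^*Y$ for a partial isometry $Y$. Hence
$$\int_{E_J}\rho=\operatorname{tr}(\gamma_J\mathcal T^*\mathcal T)\lesssim\frac{\operatorname{tr}\gamma_J}{\lambda\theta^2}+N^{1/2}(\lambda\theta)^d|E_J|.$$
Summing over $J$ gives (3.3). ∎

## 4. A phase-space Morawetz estimate

Sections 4–6 prove Proposition B. From now on $p=\frac{n+2}{n-1}$ and $\alpha=\frac{n+2}n$, so $p'=\frac{n+2}3$.

Put $k=\lambda^{1/3}$ and rescale unitarily so that length $k^{-2}$ becomes length $1$. We now write $x$ for points of $\mathbb R^n$. After rescaling, $u=Uf$ has frequencies $\approx k$, and
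$$|\nabla g|\lesssim k^{-2},\qquad L=g^{ij}\partial_i\partial_j+k^2,\qquad\|u\|+k\|Lu\|\lesssim\|f\|.$$
Proposition B becomes
$$\Big\|\sum\nu_j|Uf_j|^2\Big\|_p\lesssim k^{-6/(n+2)}\|\nu\|_{\ell^\alpha}.\tag{4.1}$$

Take a Littlewood–Paley decomposition $g=g_0+\sum_{l\ge1}g_l$, with $\hat g_l$ supported in $|\zeta|\le2^l$. Then $|g_l|\lesssim2^{-l}k^{-2}$ for $l\ge1$, and $|\partial^\beta g_0|\lesssim k^{-2}$ for $|\beta|\ge1$. Let $L_0=g_0^{ij}\partial_i\partial_j+k^2$.

Fix $\psi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. Then $u=\sum_{\xi\in\Gamma}u_\xi$, where $u_\xi=\psi(D-\xi)u$ and $\Gamma=\{\xi\in\mathbb Z^n:|\xi|\approx k\}$. Let $\Theta=c_n\langle x\rangle^{-n-3}$ have integral $1$. Define
$$h_\xi=e^{-ix\cdot\xi}u_\xi,\qquad v_\xi(x)=g_0(x)\xi,\qquad e_\xi=(|u_\xi|^2+|L_0u_\xi|^2)*\Theta,$$
$$L_\xi=e^{-ix\cdot\xi}L_0e^{ix\cdot\xi}=(k^2-g_0\xi\cdot\xi)+2iv_\xi\cdot\nabla+g_0^{ij}\partial_i\partial_j.\tag{4.2}$$
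Note that $|v_\xi|\approx k$ and $|\nabla v_\xi|\lesssim k^{-1}$. Also $e_\xi(x)\approx e_\xi(y)$ when $|x-y|\lesssim1$.

Both $h_\xi$ and $L_\xi h_\xi$ have Fourier support in a fixed ball. So for every $\beta$,
$$|\partial^\beta h_\xi|^2+|\partial^\beta L_\xi h_\xi|^2\lesssim_\beta e_\xi.\tag{4.3}$$

Let $h$ be $h_\xi$ or one of its first derivatives. The commutator $[\partial_j,L_\xi]$ has bounded coefficients, so $|L_\xi h|^2\lesssim e_\xi$. Taking the imaginary part of $\bar hL_\xi h$ gives $|v_\xi\cdot\nabla|h|^2|\lesssim|h|e_\xi^{1/2}$. Therefore, if $v$ is a fixed vector and $|v-v_\xi|\lesssim1$ along a segment $x+tv$, then on that segment
$$\Big|\frac d{dt}|h(x+tv)|\Big|\lesssim e_\xi(x+tv)^{1/2}\quad\text{for a.e. }t.\tag{4.4}$$

We also need the standard square function bound for unit cubes. For any $\psi_1\in C_c^\infty$,
$$\sum_{\xi\in\mathbb Z^n}|\psi_1(D-\xi)F|^2\lesssim|F|^2*\Theta.\tag{4.5}$$
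This follows from Parseval's identity for the periodization of $y\mapsto\check\psi_1(y)F(x-y)$. If a weight satisfies $w(x)\lesssim\langle x-y\rangle w(y)$, then $w*\Theta\lesssim w$, and the same holds for $1/w$. So (4.5) and duality give
$$\sum_\xi\int w|\psi(D-\xi)F|^2\lesssim\int w|F|^2,\qquad\int w\Big|\sum_\xi F_\xi\Big|^2\lesssim\sum_\xi\int w|F_\xi|^2,\tag{4.6}$$
where $\operatorname{supp}\hat F_\xi\subset\xi+[-1,1]^n$.

For a convex function $\phi$, write
$$\delta\phi(x,y)=\phi(x+y)+\phi(x-y)-2\phi(x).$$
This is nonnegative, even and convex in $y$, and vanishes at $y=0$.

**Lemma 4.** *There is a constant $\epsilon>0$ such that, for every convex $1$-Lipschitz function $\phi$ on $\mathbb R^n$, the weights $w_\xi(x)=1+\delta\phi(x,\epsilon v_\xi(x))$ satisfy*
$$\mathcal W:=\sum_{\xi\in\Gamma}\int w_\xi e_\xi\lesssim\|f\|^2.$$

*Proof.* Let $\|f\|=1$. The constants below do not depend on $\epsilon\in(0,1]$. We have
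$$1\le w_\xi\lesssim k,\qquad|w_\xi(x)-w_{\xi'}(x')|\lesssim|x-x'|+|\xi-\xi'|.\tag{4.7}$$
In particular $\mathcal W$ is finite. Replacing $\phi$ by $\phi*\Theta$ changes $w_\xi$ by $O(1)$. So we may assume that all derivatives of $\phi$ of positive order are bounded. Write $H=\nabla^2\phi\ge0$.

*Step 1. We show that $\sum_\xi\int H(v_\xi,v_\xi)|u_\xi|^2\lesssim1$.*

Put $\phi_1=\phi*\Theta$, $X=g\nabla\phi_1$, $\beta=g_0^{ij}\partial_i\partial_j\phi_1$ and $L'=\partial_ig^{ij}\partial_j+k^2$. Then $\|L'u\|\lesssim k^{-1}$. Integration by parts gives
$$\begin{aligned}-\operatorname{Re}\int L'u\,(2X\cdot\nabla\bar u+\beta\bar u)={}&2\operatorname{Re}\int(g\nabla u)^i\,\partial_iX^l\,\partial_l\bar u-\int(X\cdot\nabla g^{ij})\partial_iu\,\partial_j\bar u\\&+\int(\beta-\operatorname{div}X)(g\nabla u\cdot\nabla\bar u-k^2|u|^2)-\frac12\int\operatorname{div}(g\nabla\beta)|u|^2.\end{aligned}$$
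Since $\nabla g$ and $\beta-\operatorname{div}X$ are $O(k^{-2})$, the left side and the last three terms are $O(1)$. Also $\partial_iX^l=g^{lj}\partial_i\partial_j\phi_1+O(k^{-2})$. Hence
$$\int(H*\Theta)(g\nabla u,g\nabla\bar u)\lesssim1.\tag{4.8}$$
Now write $\xi u_\xi=Du_\xi-(D-\xi)u_\xi$. Apply (4.5) at the point $x$, with the matrix $H(x)^{1/2}g_0(x)$ frozen:
$$\sum_\xi H(v_\xi,v_\xi)|u_\xi|^2(x)\lesssim\int\Big(|H(x)^{1/2}g_0(x)\nabla u(y)|^2+|u(y)|^2\Big)\Theta(x-y)\,dy.$$
Use $|g_0(x)-g(y)|\lesssim k^{-2}\langle x-y\rangle$, integrate in $x$, and apply (4.8).

*Step 2. We show that $\mathcal W\lesssim1+\mathcal W_0$, where $\mathcal W_0=\sum_\xi\int w_\xi|u_\xi|^2$.*

Since $w_\xi*\Theta\lesssim w_\xi$, it suffices to bound $\sum\int w_\xi|L_0u_\xi|^2$. We have
$$L_0u_\xi=\psi(D-\xi)Lu+[g_0^{ij},\psi(D-\xi)]\partial_i\partial_ju-\sum_{l\ge1}\psi(D-\xi)(g_l^{ij}\partial_i\partial_ju).$$
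The first term contributes $O(k\|Lu\|^2)=O(1)$.

The second term involves only the $u_{\xi'}$ with $|\xi'-\xi|\lesssim1$. The commutator has kernel $O(k^{-2}\Theta(x-y))$, and $|\nabla^2u_{\xi'}|^2\lesssim k^4|u_{\xi'}|^2*\Theta$. So this term contributes $O(\mathcal W_0)$.

For the $l$-th term of the sum, partition $\Gamma$ into blocks $\mathcal B$ using cubes of side $2^l$. Let $\mathcal B^*$ be the $C2^l$-neighbourhood of $\mathcal B$ in $\Gamma$, and let $w_{\mathcal B}=\max_{\xi\in\mathcal B}w_\xi$. By (4.7), $w_{\mathcal B}\lesssim2^lw_{\xi'}$ for $\xi'\in\mathcal B^*$. By (4.6),
$$\sum_{\xi\in\mathcal B}\int w_\xi|\psi(D-\xi)(g_l^{ij}\partial_i\partial_ju)|^2\lesssim\frac{4^{-l}}{k^4}\int w_{\mathcal B}\Big|\sum_{\xi'\in\mathcal B^*}\nabla^2u_{\xi'}\Big|^2\lesssim2^{-l}\sum_{\xi'\in\mathcal B^*}\int w_{\xi'}|u_{\xi'}|^2.$$
Sum over $\mathcal B$, and then over $l$ by Minkowski's inequality.

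*Step 3. We show that $\mathcal W_0\lesssim1+\epsilon^2\mathcal W$.*

Fix $x$ and $\xi$. Put $v=v_\xi(x)$, $x_t=x+tv$ and $\Phi(t)=H(x_t)(v,v)$. Then
$$\delta\phi(x_r,\epsilon v)=\int(\epsilon-|t-r|)_+\Phi(t)\,dt.$$
For $|t|\le\epsilon$ we have $v_\xi(x_t)=v+O(1)$, so (4.4) gives
$$|u_\xi(x)|^2\lesssim|u_\xi(x_t)|^2+\epsilon\Big|\int_0^te_\xi(x_r)\,dr\Big|.$$
Multiply by $(\epsilon-|t|)\Phi(t)$ and integrate over $|t|\le\epsilon$. If $r$ lies between $0$ and $t$, then $\epsilon-|t|\le\epsilon-|t-r|$. Hence
$$\delta\phi(x,\epsilon v)|u_\xi(x)|^2\lesssim\int_{-\epsilon}^\epsilon\Phi(t)|u_\xi(x_t)|^2dt+\epsilon\int_{-\epsilon}^\epsilon\delta\phi(x_r,\epsilon v)\,e_\xi(x_r)\,dr.$$
Here $\Phi(t)\lesssim1+H(v_\xi,v_\xi)(x_t)$ and $\delta\phi(x_r,\epsilon v)\lesssim w_\xi(x_r)$. The maps $x\mapsto x_t$ are diffeomorphisms with Jacobian $1+O(k^{-1})$. Integrate in $x$, sum over $\xi$, and use Step 1.

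Steps 2 and 3 prove the lemma once $\epsilon$ is fixed small enough. ∎

Apply Lemma 4 with $\phi(x)=(k^2+|x-z|^2)^{1/2}$. Then $w_\xi\gtrsim k$ for $|x-z|\le k$, and we obtain the local energy bound
$$\sum_\xi\int_{|x-z|\le k}e_\xi\lesssim k^{-1}\|f\|^2\qquad\text{for every }z.\tag{4.9}$$

## 5. Tubes in a convex set

Fix $\epsilon_1\ll\epsilon$. For $\xi\in\Gamma$ and $y\in\epsilon_1k\mathbb Z^n$, put $v=v_\xi(y)$, and let $\pi:\mathbb R^n\to v^\perp\cong\mathbb R^d$ be the orthogonal projection. Let $\psi_0$ be the $d$-dimensional analogue of $\psi$. Consider the nonzero functions
$$\chi_T(x)=\psi\Big(\frac{x-y}{\epsilon_1k}\Big)\,\psi_0\big(\pi(x-y)-a\big),\qquad a\in\mathbb Z^d.$$
Each is supported in a closed box $T$, called a *tube*, with length $2\sqrt n\,\epsilon_1k$ in the direction $v$ and all other sides of length $2$. A tube carries its label $(\xi,y,a)$.

For fixed $\xi$, the tubes have bounded overlap and $\sum_T\chi_T=1$. On $T$ we have $v_\xi=v+O(1)$. Both $\chi_T$ and $v_\xi\cdot\nabla\chi_T$ are bounded with all derivatives.

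For a set $\mathbb S$ of tubes, put
$$u_{\mathbb S}=\sum_{T\in\mathbb S}\chi_Tu_{\xi(T)},\qquad\|u\|_{\mathbb S}^2=\sum_{T\in\mathbb S}\int_Te_{\xi(T)}.$$
In proving (4.1) we may assume $\nu_j\ge0$. Define
$$\rho_{\mathbb S}=\sum_j\nu_j|(Uf_j)_{\mathbb S}|^2,\qquad\mathfrak m(\mathbb S)=\sum_j\nu_j^\alpha\|Uf_j\|_{\mathbb S}^2.$$
Note that $\mathfrak m$ is additive in $\mathbb S$.

**Lemma 5.** *Let $K\subset\{|y|\le k\}$ be a symmetric convex body. If all tubes of $\mathbb S$ lie in a translate $z+K$, then*
$$\|\rho_{\mathbb S}\|_p\lesssim(k^{-6}|K|)^{\frac1{n+2}}\,\mathfrak m(\mathbb S)^{\frac n{n+2}}.$$

*Proof. Step 1: quasimode bounds.* Write $u_{\mathbb S}=\sum_\xi e^{ix\cdot\xi}F_\xi$, where $F_\xi$ is the sum of $\chi_Th_\xi$ over $T\in\mathbb S$ with $\xi(T)=\xi$. By (4.2), (4.3) and the bounds on $\chi_T$, for every $l$ we have
$$\sum_\xi\big(\|F_\xi\|_{H^l}^2+\|L_\xi F_\xi\|_{H^l}^2\big)\lesssim_l\|u\|_{\mathbb S}^2.$$
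Plancherel and Cauchy–Schwarz give $\|\sum e^{ix\cdot\xi}F'_\xi\|^2\lesssim\sum\|F'_\xi\|^2_{H^n}$ for any functions $F'_\xi$. Hence
$$\|u_{\mathbb S}\|+\|L_0u_{\mathbb S}\|\lesssim\|u\|_{\mathbb S}.\tag{5.1}$$
Let $\beta\in C_c^\infty(\mathbb R^n\setminus0)$ equal $1$ on a fixed neighbourhood of the annulus containing $\Gamma/k$. On the support of $1-\beta(\zeta/k)$ we have $|\zeta-\xi|\gtrsim k+|\zeta|$ for all $\xi\in\Gamma$. So the same argument gives
$$\|(1-\beta(D/k))u_{\mathbb S}\|_{H^l}\lesssim_lk^{-l}\|u\|_{\mathbb S}.\tag{5.2}$$

*Step 2: a pointwise bound.* Let $x\in T$ and $\xi=\xi(T)$. Apply (4.3) and (4.4) on the segment of $T$ through $x$ parallel to $v$. This gives
$$|h_\xi(x)|^2+|\nabla h_\xi(x)|^2\lesssim k^{-1}\int_Te_\xi.$$
By (4.2) and (4.3), it follows that $|k^2-g_0\xi\cdot\xi|^2|h_\xi(x)|^2\lesssim k\int_Te_\xi$. With $\xi'=g_0(x)^{1/2}\xi$, the two bounds combine to
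$$|u_\xi(x)|^2\lesssim k^{-1}\big\langle|\xi'|-k\big\rangle^{-2}\int_Te_\xi.$$

If $x\in T\in\mathbb S$, then $g_0(x)(\xi+[0,1]^n)\subset C(T-T)\subset2CK$. Put $K'=2Cg_0(x)^{-1/2}K$. Then
$$\sum_{T\in\mathbb S,\ T\ni x}\big\langle|\xi'|-k\big\rangle^{-2}\lesssim\int_{K'\cap\{|\zeta|\approx k\}}\big\langle|\zeta|-k\big\rangle^{-2}d\zeta\lesssim k^{-1}|K|.$$
For the last step, use polar coordinates. Since $K'$ is convex and contains $0$, the rays that meet the domain of integration fill a solid angle $O(|K|k^{-n})$. Each ray contributes $O(k^{n-1})$.

By Cauchy–Schwarz,
$$\|u_{\mathbb S}\|_\infty^2\lesssim k^{-2}|K|\,\|u\|_{\mathbb S}^2.\tag{5.3}$$

*Step 3: interpolation.* Define $W\ge0$ on $\mathcal H$ by $\|Wf\|=\|Uf\|_{\mathbb S}$. By (4.9), $\|W\|^2\lesssim k^{-1}$. By (5.1) we can write $(Uf)_{\mathbb S}=AWf$, with $A$ linear and zero on $\ker W$. Then $Af$ obeys (5.1)–(5.3) with $\|f\|$ in place of $\|u\|_{\mathbb S}$.

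The matrix $g_0(k\,\cdot)$ has bounded first and second derivatives. By (5.1) and (5.2), the map $f\mapsto k^{n/2}(\beta(D/k)Af)(k\,\cdot)$ is a quasimode map for it at frequency $k^2$. Apply Proposition A with $s=2$, and treat $(1-\beta(D/k))A$ by (5.2) and (2.1). For every orthonormal system $(f_i')$ this gives
$$\Big\|\sum_{i\le N}|Af_i'|^2\Big\|_{L^{p_2,\infty}}\lesssim k^{-\frac2{n+1}}N^{\frac n{n+1}}.$$
By (5.3) and (2.1), the corresponding $\ell^\infty\to L^\infty$ norm is $O(k^{-2}|K|)$. Real interpolation with parameter $\frac1{n+2}$ yields
$$\Big\|\sum\nu_i'|Af_i'|^2\Big\|_p\lesssim(k^{-4}|K|)^{\frac1{n+2}}\|\nu'\|_{\ell^\alpha}.\tag{5.4}$$

Let $\gamma=\sum\nu_j|f_j\rangle\langle f_j|$, and let $\nu_i',f_i'$ be the eigenvalues and orthonormal eigenvectors of $W\gamma W$. Then the sum in (5.4) is $\rho_{\mathbb S}$. By Jensen's inequality,
$$(\nu_i')^\alpha=\langle\gamma Wf_i',Wf_i'\rangle^\alpha\le\|W\|^{2(\alpha-1)}\langle\gamma^\alpha Wf_i',Wf_i'\rangle.$$
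Since $\operatorname{tr}(W\gamma^\alpha W)=\mathfrak m(\mathbb S)$, summing over $i$ gives $\|\nu'\|_{\ell^\alpha}\lesssim k^{-2/(n+2)}\mathfrak m(\mathbb S)^{1/\alpha}$. Insert this in (5.4). ∎

## 6. Proof of Proposition B

Normalize $\|\nu\|_{\ell^\alpha}=1$ and let $\rho=\sum\nu_j|Uf_j|^2$. Let $V\ge0$ have compact support, and suppose that $d\mu=V^{p'}dx$ is a probability measure. By duality, it suffices to prove
$$\int V\rho\lesssim k^{-6/(n+2)}.$$

Brenier's theorem [Br] provides a convex function $\phi$ such that $\nabla\phi$ pushes $\mu$ forward to normalized Lebesgue measure on the unit ball $\mathbb B$. We may take $\phi$ to be $1$-Lipschitz on all of $\mathbb R^n$, by replacing it with the supremum of its supporting affine functions with slopes in $\mathbb B$. Let $w_\xi$ be the weights of Lemma 4 for this $\phi$, and put $w(T)=\min_Tw_{\xi(T)}$.

### Convex cells

We use the following property of symmetric convex sets $K$:
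$$\delta\phi(z,\cdot)\le\omega\text{ on }K\quad\Longrightarrow\quad\delta\phi(x,y)\le2\omega\ \text{ for }x\in z+\tfrac12K,\ y\in\tfrac12K.\tag{6.1}$$
To see it, subtract from $\phi$ a supporting affine function at $z$. The result lies between $0$ and $\omega$ on $z+K$.

Define the symmetric convex bodies
$$K(z,\omega)=\{y:\ |y|\le k,\ \delta\phi(z,y)\le\omega\}.$$
We write $K_z$ when $\omega$ is fixed. By (6.1) and convexity, $x\in z+\frac12K_z$ implies $\frac14K_z\subset K_x$. Using this twice, we get
$$x\in z+\tfrac18K_z\quad\Longrightarrow\quad\tfrac14K_z\subset K_x\subset4K_z.\tag{6.2}$$
Let $c\in\{\frac1{16},\frac18\}$. By (6.2), the set $\{z:x\in z+cK_z\}$ lies between $x+\frac c4K_x$ and $x+4cK_x$, and $|K_z|\approx|K_x|$ on it. Thus
$$\int 1_{z+cK_z}(x)\,\frac{dz}{|K_z|}\approx1\qquad\text{for every }x.\tag{6.3}$$

Let $x_T\in T$ attain the minimum defining $w(T)$. As $\epsilon_1\ll\epsilon$, every vector in $128(T-T)$ has length at most $k$ and has the form $tv_\xi(x_T)+O(1)$ with $|t|\le\epsilon$. So $\delta\phi(x_T,\cdot)\lesssim w(T)$ on $128(T-T)$. By (6.1), there is a constant $C_1$ such that
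$$64(T-T)\subset K(x,\omega)\qquad\text{for all }x\in T,\ \omega\ge C_1w(T).\tag{6.4}$$

For dyadic $\omega$, let $\mathbb T_\omega=\{T:\omega/2<C_1w(T)\le\omega\}$, and let $\Omega_\omega$ be the union of these tubes. Only finitely many $\omega$ occur. Lemma 4, applied to each $f_j$, gives
$$\sum_\omega\omega\,\mathfrak m(\mathbb T_\omega)\lesssim1.\tag{6.5}$$

The next lemma says that a large cell carries little mass of $\mu$. The extra factor $\omega'/\omega$ will let us sum over $\omega$ without a logarithm.

**Lemma 6.** *Let $\omega'\le\omega$, $K_z=K(z,\omega)$ and $B_z=z+\frac1{16}K_z$. Then*
$$\mu(\Omega_{\omega'}\cap B_z)\,|K_z|\lesssim\omega^n\cdot\frac{\omega'}\omega.$$

*Proof.* Put $\eta=\omega'/\omega$. By John's theorem there is a linear map $J$ such that $K'=J^{-1}K_z$ satisfies $\mathbb B\subset K'\subset\sqrt n\,\mathbb B$. Note that $\|J\|\le k$ and $|\det J|\approx|K_z|$. Let $\zeta_0$ be a subgradient of $\phi$ at $z$, and define
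$$\Phi(X)=\frac{\phi(z+JX)-\phi(z)-\zeta_0\cdot JX}\omega,\qquad\Psi(\zeta)=\sup_{X\in K'}\big(\zeta\cdot X-\Phi(X)\big).$$
Then $0\le\Phi\le1$ on $K'$, and $\Psi$ is convex and $\sqrt n$-Lipschitz.

Let $x=z+JX\in\Omega_{\omega'}\cap B_z$ be a point where $\phi$ is differentiable, and put $\zeta=\nabla\Phi(X)$. Since $X+\frac12\mathbb B\subset K'$, we have $|\zeta|\le2$. Also $\Psi(\zeta)=\zeta\cdot X-\Phi(X)$.

The point $x$ lies in some $T\in\mathbb T_{\omega'}$. Choose $y\in T-T$ with $|y|\gtrsim k$. By (6.4) and (6.2), $\delta\phi(x,y)\le\omega'$ and $y\in\frac1{16}K_z$. So $Y=J^{-1}y$ satisfies
$$|Y|\gtrsim1,\qquad X\pm Y\in K',\qquad\delta\Phi(X,Y)\le\eta.$$
Let $\mathbf e_i$ be the coordinate vectors. Testing the supremum defining $\Psi$ at $X\pm Y$ gives $\delta\Psi(\zeta,t\mathbf e_i)\ge2t|Y_i|-\eta$ for $t>0$. With $t=C\eta$ and $C$ large, it follows that $\zeta$ belongs to
$$\mathcal Z=\Big\{\zeta:\ |\zeta|\le2,\ \sum_i\delta\Psi(\zeta,t\mathbf e_i)\ge\eta\Big\}.$$

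A convex Lipschitz function $F$ of one variable satisfies $\int_{\mathbb R}\delta F(r,t)\,dr=t^2(F'(\infty)-F'(-\infty))$. By Fubini and Chebyshev, $|\mathcal Z|\lesssim t^2/\eta\lesssim\eta$.

So $\nabla\phi$ maps $\mu$-almost all of $\Omega_{\omega'}\cap B_z$ into $\zeta_0+\omega(J^{\mathsf T})^{-1}\mathcal Z$, which has Lebesgue measure $O(\omega^n\eta/|K_z|)$. The push-forward property of $\nabla\phi$ completes the proof. ∎

### Summation

Fix $\omega'\le\omega$ and a measurable set $E\subset\Omega_{\omega'}$. Let $\mathbb S_z$ be the set of tubes in $\mathbb T_\omega$ that meet $B_z$. By (6.4) and (6.2), these tubes lie in $z+\frac18K_z$. On $B_z$ we have $\rho_{\mathbb T_\omega}=\rho_{\mathbb S_z}$. Hölder's inequality and Lemmas 5 and 6 give
$$\begin{aligned}\int_{E\cap B_z}V\rho_{\mathbb T_\omega}&\lesssim\mu(E\cap B_z)^{\frac3{n+2}}(k^{-6}|K_z|)^{\frac1{n+2}}\mathfrak m(\mathbb S_z)^{\frac n{n+2}}\\&\lesssim\Big(k^{-6}\frac{\omega'}\omega\Big)^{\frac1{n+2}}\mu(E\cap B_z)^{\frac2{n+2}}\big(\omega\,\mathfrak m(\mathbb S_z)\big)^{\frac n{n+2}}.\end{aligned}$$
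Integrate against $dz/|K_z|$ and use Hölder's inequality. Then apply (6.3) to the points of $E$ and to one point of each tube. The result is
$$\int_EV\rho_{\mathbb T_\omega}\lesssim\Big(k^{-6}\frac{\omega'}\omega\Big)^{\frac1{n+2}}\mu(E)^{\frac2{n+2}}\big(\omega\,\mathfrak m(\mathbb T_\omega)\big)^{\frac n{n+2}}.\tag{6.6}$$

The sets $\Omega^\circ_\omega=\Omega_\omega\setminus\bigcup_{\omega'<\omega}\Omega_{\omega'}$ partition $\mathbb R^n$. On $\Omega^\circ_\omega$ only the families $\mathbb T_{2^l\omega}$ with $l\ge0$ contribute, so there
$$\rho^{1/2}\le\sum_{l\ge0}\rho_{\mathbb T_{2^l\omega}}^{1/2}.$$
By Minkowski's inequality, (6.6), Hölder's inequality in $\omega$, and (6.5),
$$\Big(\int V\rho\Big)^{1/2}\le\sum_{l\ge0}\Big(\sum_\omega\int_{\Omega^\circ_\omega}V\rho_{\mathbb T_{2^l\omega}}\Big)^{1/2}\lesssim\sum_{l\ge0}\big(k^{-6}2^{-l}\big)^{\frac1{2(n+2)}}\lesssim k^{-\frac3{n+2}}.$$
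This proves (4.1), and hence Proposition B. ∎

## 7. Sharpness

**The power of $\lambda$.** The first expression in $\kappa_s(p)$ is forced by the examples of [SS1, ST, KST1]. They concentrate on tubes of width $\lambda^{-2/(2+s)}$ and length $\lambda^{\sigma-1}$.

The second expression is forced already on the flat torus. Along a sequence $\lambda\to\infty$ we have $\dim E_\lambda\gtrsim\lambda^{n-\sigma}$. The normalized sum $f$ of all the exponentials in $E_\lambda$ then satisfies $|f|^2\gtrsim\lambda^{n-\sigma}$ on a ball of radius $c/\lambda$.

**The exponent $\alpha$ for $s\ge1$.** By min–max comparison with a smooth metric, $P$ has $\approx\lambda^n$ eigenvalues below $\lambda^2$. So $N=\dim E_\lambda\gtrsim\lambda^d$ along a sequence $\lambda\to\infty$.

Apply (1.1) to an orthonormal basis of $E_\lambda$, with all $\nu_j=1$. The density has integral $N$, so $N\lesssim\lambda^\kappa N^{1/\alpha}$. This forces $d/\alpha'\le\kappa$, the necessary condition noted in [CNS]. Equality holds for every $p$ in Theorem 1, and for $p\ge p_1$ in Theorem 2.

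**The exponent $\alpha$ for $s<1$ and $p\ge p_1$.** On the flat torus, the annulus $\lambda\le|\xi|\le\lambda+\lambda^{1-s}$ contains $N\approx\lambda^{sd}$ disjoint cubes of side $c\lambda^{1-s}$. Their normalized Dirichlet kernels $f_j$ are orthonormal, and $|f_j|^2\gtrsim\lambda^{n(1-s)}$ on a common ball of radius $c\lambda^{s-1}$. So (1.1) with $\kappa=\kappa_s(p)$ implies
$$N\lambda^{(1-s)n/p'}\lesssim\lambda^{n/p'-s}N^{1/\alpha}.$$
This forces $\alpha\le pd/n$, and completes the proofs of Theorems 1 and 2. ∎
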